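\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\caA}{\mathcal A}
\newcommand{\caB}{\mathcal B}
\newcommand{\caC}{\mathcal C}
\newcommand{\caF}{\mathcal F}
\newcommand{\caH}{\mathcal H}
\newcommand{\caK}{\mathcal K}
\newcommand{\caR}{\mathcal R}
\newcommand{\caS}{\mathcal S}
\newcommand{\caT}{\mathcal T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbL}{\mathbb L}
\newcommand{\sfM}{\mathsf M}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Past}{\mathrm{Past}}
\newcommand{\nn}[1]{\lVert #1\rVert}

\title{CRT symmetry and reflection positivity\\ of invertible lattice phases}
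\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The field theoretic classification of invertible phases relies on CRT symmetry and reflection positivity, which a lattice ground state need not have. We prove that every invertible phase of lattice fermions or spins, in any dimension and with any on-site unitary symmetry, contains a CRT-invariant, reflection positive state. We also prove that the complex conjugate of an invertible state is its inverse.
\end{abstract}

\section{Introduction}
Symmetry protected topological (SPT) phases go back to Gu and Wen \cite{GW}. An SPT state is a symmetric state which can be produced from a product state by a local Hamiltonian evolution. Two such states are in the same phase if a symmetric evolution connects them. More generally, a state is invertible if it can be produced in this way after stacking with a second state. Invertible phases are predicted to be classified by bordism invariants \cite{KTTW,FH}. The prediction is derived for relativistic field theories. These have CRT symmetry, that is, an anti-linear reflection of space, and they are reflection positive. A general lattice model has neither property.

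This difference has appeared in rigorous work. Ogata \cite{2df} constructed an index of two-dimensional fermionic SPT phases with values in a doubled version of the predicted group. She showed in \cite{CRT} that the index takes the predicted form if CRT symmetry is imposed on the model. Sopenko \cite{Sop} proved that invertible phases of two-dimensional spin systems have reflection positive representatives and are inverted by complex conjugation. His equivalence relation is defined by automorphisms of cones. It is a priori weaker than equivalence under Hamiltonian evolutions, and his representatives come with no bound on the correlation length. He also explains the obstacle. A reflection positive state is built from its restriction to a half-space by canonical purification, and this can create long-range correlations even if one starts from the output of a finite depth circuit.

In this paper we overcome the obstacle by cutting along a suitably chosen rough surface. We obtain both statements in every dimension, for fermions as well as spins, with symmetry, and for equivalence under Hamiltonian evolutions.

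More precisely, let $\bbL\subset\bbZ^D$ carry the $\ell^\infty$-distance. We write $B_r(x)$ for closed balls and $X^{+r}$ for the closed $r$-neighbourhood of $X$. Fix a group $G$. A \emph{system} on $\bbL$ assigns to each site $x$ the algebra $\caA_x$ of all operators on a finite dimensional $\bbZ_2$-graded Hilbert space $\caK_x$, with an action of $G$ by graded automorphisms. We assume that only finitely many isomorphism classes of these data occur, and that each $\caA_x$ has a $G$-invariant even pure state. Spin systems are those with trivial grading. Let $\caA_X$ be the graded tensor product over $X$, and $\caA=\caA_\bbL$. We denote the grading by $\Theta$, the degree of a homogeneous element by $\partial a$, the action by $\beta_g$, the tracial state by $\tau$, and the $\tau$-preserving conditional expectation onto $\caA_X$ by $\Pi_X$. All states are even. ``Invariant'' means $G$-invariant, a \emph{product state} is a product of pure on-site states, and $\hot$ denotes stacking.

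Let $H_x(t)$, $x\in\bbL$, $t\in[0,1]$, be even self-adjoint elements, continuous in $t$, with
\begin{align}\label{gen}
\sup_{x,t}\nn{H_x(t)}<\infty,\qquad
\sup_{x,t}\nn{H_x(t)-\Pi_{B_r(x)}H_x(t)}=O(r^{-\infty}).
\end{align}
They generate automorphisms by $\frac{d}{dt}\alpha_t=\alpha_t\circ\sum_x i[H_x(t),\cdot\,]$, $\alpha_0=\id$. Following \cite{KSY}, we call $\alpha_1$ a \emph{locally generated automorphism} (LGA). It is \emph{symmetric} if the $H_x(t)$ are invariant. A state is \emph{short-range entangled} if it equals $\omega_0\circ\alpha$ for a product state $\omega_0$ and an LGA $\alpha$. A state $\omega$ on $\bbZ^d$, $d\ge1$, is \emph{invertible} if $\omega\hot\omega'$ is short-range entangled for some state $\omega'$ of another system on $\bbZ^d$. No symmetry is required of $\omega'$, $\omega_0$ or $\alpha$ here, so SPT states are invertible.

To define phases we use the stabilization of Kubota \cite{Kub}, in which ancillas may extend into one virtual direction. Identify $\bbZ^d$ with the layer $j=0$ of the wedge
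\begin{align}
W_c=\{(x,j)\in\bbZ^d\times\bbZ \mid 0\le j\le c(1+|x|)\}.
\end{align}
Invariant states $\omega_1,\omega_2$ are \emph{in the same phase}, $\omega_1\approx\omega_2$, if there are invariant product states $p_1,p_2$ on some $W_c$ such that $\omega_1\hot p_1$ and $\omega_2\hot p_2$ are related by an equivariant on-site isomorphism and a symmetric LGA.

Every system has a complex conjugate $\bar\caA$, with an anti-linear isomorphism $a\mapsto\bar a$ which preserves the grading and the action. The conjugate of a state is given by $\bar\omega(\bar a)=\overline{\omega(a)}$. Write points of $\bbZ^d$ as $(x_1,y)$ with $y\in\bbZ^{d-1}$, and set
\begin{align}
H_L=\{x_1\le-1\},\qquad \caR(x_1,y)=(-x_1-1,y).
\end{align}
The \emph{mirror double} of a system $\caB$ on $H_L$ is the system $\caA$ on $\bbZ^d$ with $\caB_x$ at $x$ and $\bar\caB_x$ at $\caR x$. Its CRT symmetry is the anti-linear automorphism $\varsigma$ exchanging $a$ and $\bar a$. It satisfies
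\begin{align}\label{crt}
\varsigma^2=\id,\qquad \varsigma\Theta=\Theta\varsigma,\qquad
\varsigma\beta_g=\beta_g\varsigma,\qquad \varsigma(\caA_X)=\caA_{\caR X}.
\end{align}
A state $\Psi$ is \emph{CRT-invariant} if $\Psi(\varsigma(a))=\overline{\Psi(a)}$ for all $a$. It is \emph{reflection positive} if
\begin{align}\label{rp}
i^{\partial a}\,\Psi\bigl(a\,\varsigma(a)\bigr)\ge0\qquad\text{for all homogeneous } a\in\caA_{H_L}.
\end{align}
The factor $i^{\partial a}$ is the usual twist for fermions \cite{JJ}.

If $f:\bbZ^d\to\bbZ^d$ is Lipschitz with fibres of bounded size, $f_*\omega$ denotes the state $\omega$ with the degrees of freedom at $x$ moved to $f(x)$. This operation preserves (\ref{gen}), and hence invertibility. For a Lipschitz function $n:\bbZ^{d-1}\to\bbZ$ we set $\caS_n(x_1,y)=(x_1-n(y),y)$.

\begin{rem}
Suppose that all sites carry the same algebra and action, and that $\caA$ is given with some $\varsigma$ satisfying (\ref{crt}), as in \cite{CRT}. Then $\caS_n$ acts on $\caA$, and $a\bar b\mapsto a\varsigma(b)$ identifies the mirror double of $\caA_{H_L}$ with $\caA$. The state $\Psi$ below is then a state of the original algebra, invariant under the prescribed $\varsigma$.
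\end{rem}

Here are our two theorems.

\begin{thm}\label{main}
Let $\omega$ be an invariant invertible state on $\bbZ^d$. There is a $1$-Lipschitz function $n:\bbZ^{d-1}\to\bbZ$, with $n(0)=0$ and $n(y)=o(|y|)$, such that the restriction of $(\caS_n)_*\omega$ to $H_L$ extends to a state $\Psi$ on the mirror double with the following properties.
\begin{description}
\item[(i)] $\Psi$ is $G$-invariant, CRT-invariant and reflection positive.
\item[(ii)] $\Psi$ is invertible. It is short-range entangled if $\omega$ is.
\item[(iii)] $\Psi\approx\omega$.
\end{description}
\end{thm}

\begin{thm}\label{conj}
Let $\omega$ be an invariant invertible state on $\bbZ^d$. Then $\omega\hot\bar\omega=\hat\tau\circ\alpha$ for a symmetric LGA $\alpha$ of $\caA\hot\bar\caA$. Here $\hat\tau$ is the invariant product state in which each $\caA_x$ is maximally entangled with $\bar\caA_x$, see (\ref{pur}).
\end{thm}

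Ancillas on a wedge enter only in (iii). In particular, Theorem \ref{conj} needs no ancillas. The results concern states with superpolynomial tails, and we do not claim that $\Psi$ has a parent Hamiltonian of finite range.

\begin{cor}\label{coro}
For every invariant invertible $\omega$ we have $\caR_*\bar\omega\approx\omega$, and both $\bar\omega$ and $\caR_*\omega$ represent the inverse phase. If $\omega$ has an on-site anti-linear symmetry, then $\omega\hot\omega$ is short-range entangled.
\end{cor}

\section{Proof}
We first show that a state is short-range entangled once circuits approximate it locally with superpolynomial accuracy. To build such circuits for a canonical purification, we need the restricted state to be almost Markov at every position and every scale. Proposition \ref{cut}, the central step, produces cuts with this property.

Several ingredients have earlier sources. Canonical purification \cite{Wor} was applied to this problem in \cite{Sop}. Its relation to Markov states and to phases is studied in \cite{HSWZ}, and the use of the Markov property to undo noise layer by layer is found in \cite{SH}. The quantity (\ref{delta}) is the one in axiom A1 of \cite{SKK}. Lemma \ref{ext} is a form of the local extendibility of \cite{KKR,KKiR,LL}. Lemma \ref{markov} adapts the resolvent argument of \cite{CV}. The implication (a)$\Rightarrow$(b) of Lemma \ref{crit} is standard, compare \cite{HHKL}. Proposition \ref{cone} is an Eilenberg swindle of the kind used in \cite{Kub}.

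Below, $C$ denotes constants which depend only on the dimension of the lattice and on $\max_x\dim\caK_x$. Bounds $O(\cdot^{-\infty})$ may depend on the given state but are uniform in position. We use the following consequences of the Lieb--Robinson bound \cite{NSY,KS}. The LGAs form a group, as do the symmetric ones. Moreover
\begin{align}\label{lr}
\nn{(\id-\Pi_{X^{+r}})\alpha_t^{\pm1}(a)}\le |X|\,\nn a\, O(r^{-\infty}),\qquad a\in\caA_X,
\end{align}
where the decay depends only on the bounds in (\ref{gen}).

\subsection{Approximation by circuits}
A \emph{layer} is a product of automorphisms $a\mapsto u^*au$, where the gates $u$ are even unitaries with disjoint supports of bounded diameter. A \emph{circuit} $\gamma$ is a finite product of layers, and applying it to a state $\psi$ gives $\psi\circ\gamma$. Its \emph{range} is the sum, over the layers, of the largest diameter of a gate. If the range is at most $\ell$, then $\gamma^{\pm1}(\caA_X)\subset\caA_{X^{+\ell}}$. A circuit is \emph{symmetric} if its gates are invariant. Taking logarithms of the gates, we see that a (symmetric) circuit is a (symmetric) LGA.

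Let $\omega_0$ be a product state and let $1-q_x$ be its support projection in $\caA_x$. Write $\nn a_\psi=\psi(a^*a)^{1/2}$. Let $\gamma$ have range at most $\ell$ and put $\varphi=\omega_0\circ\gamma^{-1}$. For finite $X$, the even projection $P_X=\gamma\bigl(\prod_{y\in X^{+\ell}}(1-q_y)\bigr)\in\caA_{X^{+2\ell}}$ satisfies
\begin{align}\label{proj}
\varphi(P_X)=1,\qquad P_XaP_X=\varphi(a)P_X,\qquad \nn{aP_X}=\nn a_\varphi,\qquad a\in\caA_X.
\end{align}
If $\nn{\gamma(q_y)}_\psi\le\varepsilon$ for all $y$, then $\nn{1-P_X}_\psi\le|X^{+\ell}|^{1/2}\varepsilon$. Hence, for $a\in\caA_X$,
\begin{align}\label{close}
|\psi(a)-\varphi(a)|,\quad \bigl|\nn a_\psi-\nn a_\varphi\bigr|\ \le\ 3|X^{+\ell}|^{1/2}\varepsilon\nn a.
\end{align}

\begin{lem}\label{crit}
For a state $\psi$ on $\bbL\subset\bbZ^D$ the following are equivalent.
\begin{description}
\item[(a)] $\psi=\omega_0\circ\alpha$ for an LGA $\alpha$.
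\item[(b)] There are circuits $\gamma_\ell$ of range at most $\ell$ with $\sup_x\nn{\gamma_\ell(q_x)}_\psi=O(\ell^{-\infty})$.
\end{description}
The circuits can be chosen with $2^D$ layers. If $\omega_0$ is invariant, the equivalence also holds with $\alpha$ and $\gamma_\ell$ symmetric.
\end{lem}

\begin{proof}
Assume (a), and let $H_x(t)$ generate $\alpha^{-1}$. Tile $\bbZ^D$ by cubes of side $L$, with $2^D$ colours, so that cubes of equal colour are at distance more than $L$. Let $\alpha^c_t$ be generated by the $H_x$ with $x$ of colour at most $c$. Then $\kappa^c_t=\alpha^c_t(\alpha^{c-1}_t)^{-1}$ is generated by the terms $\alpha_t^{c-1}(H_x(t))$ with $x$ of colour $c$. By (\ref{lr}) they satisfy (\ref{gen}) uniformly in $L$.

Replace each term by its image under $\Pi_{B_{L/3}(x)}$. Terms from different cubes now have disjoint supports, so the resulting evolution $\gamma^c$ is a layer. By Duhamel's formula, $\nn{\kappa_1^c(a)-\gamma^c(a)}\le\nn a\,O(L^{-\infty})$ for $a$ supported in a ball of radius $CL$. Since $\alpha^{-1}=\kappa_1^{2^D}\cdots\kappa_1^1$, telescoping gives $\nn{\alpha^{-1}(q_x)-\gamma^{2^D}\cdots\gamma^1(q_x)}=O(L^{-\infty})$. This proves (b).

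For the converse we use a Newton iteration. One step is the following.

\smallskip\noindent
\emph{Claim. Let $\gamma$ have range at most $\ell$, where $\ell\ge1$ is an integer and $\ell^D\delta\le1$. Suppose that $\nn{q_x}_\psi\le\delta$ and $\nn{\gamma(q_x)}_\psi\le\delta^2$ for all $x$. Then there is a circuit $\eta$ with $2^D$ layers, range at most $C\ell$, and gates $e^{-K}$ with $\nn K\le C\ell^D\delta$, such that $\nn{\eta(q_x)}_\psi\le C\ell^{2D}\delta^2$ for all $x$.}
\smallskip

Put $\varphi=\omega_0\circ\gamma^{-1}$. By (\ref{close}), $\nn{q_x}_\varphi\le C\delta$. Therefore
\begin{align}\label{pair}
\varphi(q_yq_{y'})=\varphi(q_y)\varphi(q_{y'})\le C\delta^4\qquad\text{if } |y-y'|>2\ell.
\end{align}
Fix a total order of $\bbL$ and set
\begin{align*}
a_y=q_y\prod_{y'<y,\ |y'-y|\le2\ell}(1-q_{y'}),\qquad
K_y=[a_y,P_{B_{2\ell}(y)}]\in\caA_{B_{4\ell}(y)}.
\end{align*}
Then $K_y$ is even and $K_y^*=-K_y$. By (\ref{proj}), $\nn{K_y}\le2\nn{a_y}_\varphi\le C\delta$ and $\nn{K_y-a_y}_\varphi=\varphi(a_y)\le C\delta^2$.

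Tile $\bbZ^D$ by cubes of side $10\ell$, coloured as above. Let $\eta$ have one layer for each colour, with the gate $\exp(-\sum_{y\in I}K_y)$ for each cube $I$. At most $C$ gates enter $\eta(q_x)$. Expanding them, we get
\begin{align*}
\Bigl\lVert\eta(q_x)-q_x-\sum_{y\in B_{4\ell}(x)}[K_y,q_x]\Bigr\rVert\le C\ell^{2D}\delta^2.
\end{align*}
Since $\nn{K_yq_x}_\varphi\le C\delta^2$, it follows that
\begin{align*}
\nn{\eta(q_x)}_\varphi\le\Bigl\lVert q_x\Bigl(1-\sum_{y\in B_{4\ell}(x)}a_y\Bigr)\Bigr\rVert_\varphi+C\ell^{2D}\delta^2.
\end{align*}
The operator on the right is a function of the commuting projections $q_y$, $y\in B_{6\ell}(x)$, and is bounded by $C\ell^D$. Consider a joint eigenspace on which $q_x=1$ and all these sites with $q_y=1$ are within $2\ell$ of one another. Exactly one $a_y$ equals $1$ there, so the operator vanishes. By (\ref{pair}) the remaining eigenspaces with $q_x=1$ have total weight at most $C\ell^{2D}\delta^4$. Hence $\nn{\eta(q_x)}_\varphi\le C\ell^{2D}\delta^2$, and (\ref{close}) gives the claim.

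Now assume (b). For each $\delta\in(0,1)$ there is a circuit $\gamma^{(\delta)}$ with $\sup_x\nn{\gamma^{(\delta)}(q_x)}_\psi\le\delta$ and range at most an integer $\lambda(\delta)\ge1$, where $\lambda(\delta)=O(\delta^{-\epsilon})$ for every $\epsilon>0$. Let $\delta_0\le1/2$, $\delta_{m+1}=\delta_m^{3/2}$ and $\theta_0=\gamma^{(\delta_0)}$. Suppose that $\theta_m$ is a circuit with $\sup_x\nn{\theta_m(q_x)}_\psi\le\delta_m$. Apply the claim to $\psi\circ\theta_m$ and $\gamma=\theta_m^{-1}\gamma^{(\delta_m^2)}$, with $\ell_m=\mathrm{range}(\theta_m)+\lambda(\delta_m^2)$. Call the result $\eta_m$ and put $\theta_{m+1}=\theta_m\eta_m$.

We have $\ell_{m+1}\le C\ell_m+\lambda(\delta_{m+1}^2)$. As $\delta_m\le2^{-(3/2)^m}$, this gives $\ell_m=O(\delta_m^{-\epsilon})$ for every $\epsilon>0$, uniformly in $m$ and $\delta_0$. So for small $\delta_0$ the inequalities $\ell_m^D\delta_m\le1$ and $C\ell_m^{2D}\delta_m^2\le\delta_{m+1}$ hold for all $m$, and the induction continues.

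Run the layers of $\eta_m$, with continuous time profiles vanishing at their endpoints, during $[1-2^{-m},1-2^{-m-1}]$. The terms of the generator have diameter at most $C\ell_m$ and norm at most $C2^m\ell_m^D\delta_m$. Since $2^m\ell_m^p\delta_m\to0$ for every $p$, they satisfy (\ref{gen}). The resulting LGA $\eta$ has $\psi\theta_0\eta(q_x)=\lim_m\psi\theta_m(q_x)=0$ for all $x$. Thus $\psi\theta_0\eta=\omega_0$, which is (a). Every construction above preserves invariance.
\end{proof}

\subsection{Entropy}
Let $S(X)$ be the entropy of a given state $\varphi$ on $\caA_X$, for finite $X$. For disjoint sets put $S(E|B)=S(E\cup B)-S(B)$ and $I(E:U|B)=S(E|B)-S(E|B\cup U)$. The identity $\Pi_X\Pi_{X'}=\Pi_{X\cap X'}$ and strong subadditivity, $I(E:U|B)\ge0$, hold also for fermions \cite{AM}.

Fix a finite set $Y$, and a purification $\Omega\in\caK_Y\otimes\caK'$ of $\varphi|_{\caA_Y}$ in an ordinary tensor product. For $A\subset Y$, let $\Gamma_A\in\caA_A$ be the parity operator. The map $b\mapsto b\Gamma_A^{\partial b}$ is an isomorphism of $\caA_{Y\setminus A}$ onto the commutant of $\caA_A$ in $\caA_Y$. It preserves $\varphi$, because $\varphi$ is even. So the mutual information between $\caA_A$ and $\caK'$ is
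\begin{align*}
J_Y(A)=S(A)+S(Y)-S(Y\setminus A).
\end{align*}
In particular $J_Y$ is increasing, from $0$ to $2S(Y)$. For $E\subset Y$ and any set $X$, put $B=(X\cap Y)\setminus E$ and $B'=Y\setminus(X\cup E)$, and define
\begin{align}\label{delta}
\Delta_\varphi(E,Y;X)=J_Y(B\cup E)-J_Y(B)=S(E|B)+S(E|B').
\end{align}
This quantity is non-negative and additive under stacking. It depends only on $\varphi|_{\caA_Y}$ and on $B$. By Fannes' inequality, a change of $\varphi|_{\caA_Y}$ by $\varepsilon$ in norm changes it by at most $C|Y|\varepsilon^{1/2}$.

Let $U$ be finite and disjoint from $Y$. Monotonicity of $J_{Y\cup U}$ gives $S(E|B\cup U)+S(E|B')\ge0$. Together with strong subadditivity this yields
\begin{align}\label{cmi}
I(E\cap X:U|B)\le I(E:U|B)\le\Delta_\varphi(E,Y;X).
\end{align}

The next lemma says that the region $E$ can be restored at the price of shrinking $X$ along a surface which surrounds $E$.

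\begin{lem}\label{ext}
Let $\varphi=\omega_0\circ\gamma^{-1}$, with $\omega_0$ a product state and $\gamma$ of range at most $r$. Let $E^{+r}\subset Z$, $Z^{+r}\subset Y$ and $X'\subset X\subset Y$. Assume that $Z^{+r}\cap (X')^{+2r}\subset X$. Then
\begin{align*}
J_Y(X'\cup E)\le J_Y(X\setminus E).
\end{align*}
\end{lem}

\begin{proof}
Let $p=\gamma(\prod_{y\in Z}(1-q_y))\in\caA_Y$, so that $(p\otimes1)\Omega=\Omega$. Define a unital completely positive map $\caT:\caA\to\gamma(\caA_{Z^c})$ by $pap=\caT(a)p$. Then $\caT(ab)=\varphi(a)b$ for $a\in\gamma(\caA_Z)$ and $b$ in its graded commutant $\gamma(\caA_{Z^c})$. If $F\supset Z^{+r}$ is finite, $\caA_F$ contains the graded matrix algebra $\gamma(\caA_Z)$. It is therefore spanned by such products with $b\in\caA_F$, and $\caT(\caA_F)\subset\caA_F$.

Put $A=X'\cup E$. The map $\gamma^{-1}\caT\gamma$ evaluates $\omega_0$ on $Z$, so $\caT(\caA_A)$ is supported in $(A^{+r}\setminus Z)^{+r}$. By the previous paragraph it is also supported in $A\cup Z^{+r}$. A site $y$ in both sets is within $r$ of $Z^c$, so $y\notin E$. It is within $2r$ of $X'$, because $E^{+r}\subset Z$. It lies in $X'$ or in $Z^{+r}$, and so $y\in X$. Thus $\caT(\caA_A)\subset\caA_{X\setminus E}$.

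For $a\in\caA_A$ and any operator $c$ on $\caK'$,
\begin{align*}
\langle\Omega,(\caT(a)\otimes c)\Omega\rangle=\langle\Omega,(pap\otimes c)\Omega\rangle=\langle\Omega,(a\otimes c)\Omega\rangle.
\end{align*}
Mutual information does not increase under a channel on one party. This proves the lemma.
\end{proof}

\subsection{Canonical purification}
Put $\hat\caA_X=\caA_X\hot\bar\caA_X$. For finite $F$, let $\caH_F$ be $\caA_F$ with the inner product $\tau(\xi^*\xi')$ and norm $\nn\cdot_2$. Let $a\in\caA_F$ act by left multiplication, and set
\begin{align*}
\bar b\,\xi=\xi b^*\quad(b\text{ even}),\qquad \bar b\,\xi=-i\,\Theta(\xi)b^*\quad(b\text{ odd}).
\end{align*}
This is a $*$-representation of the matrix algebra $\hat\caA_F$, irreducible by a dimension count. For $F\subset F'$, the inclusion $\caH_F\subset\caH_{F'}$ is isometric and intertwines the actions of $\hat\caA_F$.

Let $\rho_F\in\caA_F$ be the density of $\varphi|_{\caA_F}$ with respect to $\tau$. The unit vector $\rho_F^{1/2}$ defines the pure state
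\begin{align}\label{pur}
\hat\varphi_F(a\bar b)=(-i)^{\partial b}\,\tau\bigl(\rho_F^{1/2}a\rho_F^{1/2}b^*\bigr).
\end{align}
The following properties are read off from this formula. The state $\hat\varphi_F$ restricts to $\varphi$ and to $\bar\varphi$. It is invariant if $\varphi$ is. It is invariant under the anti-linear exchange of $a$ and $\bar a$, and $i^{\partial a}\hat\varphi_F(a\bar a)\ge0$. The purification of $\varphi\hot\varphi'$ restricts to the pure states $\hat\varphi_F$ and $\hat\varphi'_F$, so it is their product.

For $\varphi=\tau$ we obtain a product state $\hat\tau$. Let $e_x\in\hat\caA_x$ be its support projection. It is even and invariant. It fixes $1\in\caH_F$ and commutes with $\caA_{F\setminus\{x\}}$, so by counting dimensions it is the projection onto $\caH_{F\setminus\{x\}}$.

\begin{lem}\label{markov}
Let $\varphi$ be a state on $\caA_Y$ with $\Delta_\varphi(E,Y;X)\le\varepsilon$, where $0<\varepsilon\le1$. There is an even unitary $u\in\hat\caA_{X\cap Y}$, invariant if $\varphi$ is, with the following property. For every extension of $\varphi$ to $\caA$ and every finite $F$ with $F\cap Y=X\cap Y$,
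\begin{align*}
\nn{\rho_F^{1/2}-u\rho_{F\setminus E}^{1/2}}_2\le C|E|^{1/2}\varepsilon^{1/4}.
\end{align*}
\end{lem}

\begin{proof}
Replace $E,Y$ by $E\cap X,Y\cap X$. If $E$ is now empty, take $u=1$. We have $E\subset Y\subset F$, and $I:=I(E:F\setminus Y|Y\setminus E)\le\varepsilon$ by (\ref{cmi}).

Assume first that $\rho_F$ is invertible. Set
\begin{align*}
\rho_1=\rho_F,\quad\sigma_1=\rho_{F\setminus E},\quad\rho_0=\rho_Y,\quad\sigma_0=\rho_{Y\setminus E},\quad \xi_j=\sigma_j^{1/2}.
\end{align*}
Let $\sfM_j\xi=\rho_j\xi\sigma_j^{-1}$, acting on $\caH_Y$ for $j=0$ and on $\caH_F$ for $j=1$. Since $\Pi_Y\sigma_1=\sigma_0$ and $\Pi_Y\rho_1=\rho_0$, the map $W(a\xi_0)=a\xi_1$, $a\in\caA_Y$, is an isometry with $W^*\sfM_1W=\sfM_0$. Hence the vector $w_t=(\sfM_1+t)^{-1}\xi_1-W(\sfM_0+t)^{-1}\xi_0$ satisfies
\begin{align*}
t\nn{w_t}_2^2\le\langle w_t,(\sfM_1+t)w_t\rangle
=\langle\xi_1,(\sfM_1+t)^{-1}\xi_1\rangle-\langle\xi_0,(\sfM_0+t)^{-1}\xi_0\rangle.
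\end{align*}
The numbers $\langle\xi_j,\sfM_j\log\sfM_j\,\xi_j\rangle=\tau(\rho_j\log\rho_j-\rho_j\log\sigma_j)$ differ by $I$, and $\langle\xi_j,\sfM_j\xi_j\rangle=1$. From $\lambda\log\lambda=\int_0^\infty(\frac\lambda{1+t}-1+\frac t{\lambda+t})dt$ we obtain
\begin{align}\label{l2}
\int_0^\infty t^2\nn{w_t}_2^2\,dt\le I.
\end{align}

Let $\nu=\dim\caK_E$. The density $\sigma_j$ is the average of $\nu^2$ unitary conjugates of $\rho_j$, one of which is $\rho_j$. So $\rho_j\le\nu^2\sigma_j$, and $\nn{\sfM_j\xi_j}_2^2=\tau(\rho_j^2\sigma_j^{-1})\le\nu^2$. Since $t(\sfM_j+t)^{-1}=1-\sfM_j(\sfM_j+t)^{-1}$ and $W\xi_0=\xi_1$, this gives $t\nn{w_t}_2\le2\min(1,\nu/t)$.

Now use $\lambda^{1/2}=\frac1\pi\int_0^\infty t^{-1/2}(1-\frac t{\lambda+t})dt$. Put $T=\nu^2/\varepsilon$. Apply (\ref{l2}) and the Cauchy--Schwarz inequality on $[1/T,T]$, and the last bound elsewhere. We get
\begin{align}\label{root}
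\nn{\rho_1^{1/2}-W\rho_0^{1/2}}_2\le\int_0^\infty t^{1/2}\nn{w_t}_2\,dt
\le8\varepsilon^{1/2}+\bigl(2I\log(\nu^2/\varepsilon)\bigr)^{1/2}.
\end{align}
For $I\le\varepsilon$ the right hand side is at most $C|E|^{1/2}\varepsilon^{1/4}$.

We have $W\rho_0^{1/2}=\rho_0^{1/2}\sigma_0^{-1/2}\sigma_1^{1/2}$. Taking adjoints, (\ref{root}) bounds $\nn{\rho_F^{1/2}-\rho_{F\setminus E}^{1/2}v}_2$, where $v=\sigma_0^{-1/2}\rho_0^{1/2}\in\caA_Y$ is even. As $\Pi_{F\setminus E}(vv^*)=1$, right multiplication by $v$ is isometric on $\caH_{F\setminus E}$. So $\overline{v^*}\prod_{x\in E}e_x$ is an even partial isometry in $\hat\caA_Y$. It depends only on $\rho_Y$ and is invariant if $\varphi$ is. Extend it to a unitary $u$ in the finite dimensional $C^*$-algebra of even (and, if $\varphi$ is invariant, invariant) elements.

In general, apply this to $(1-\eta)\rho_F+\eta$. The unitaries $u_\eta$ depend only on $\rho_Y$ and $\eta$. Let $u$ be a limit point as $\eta\to0$. The bound passes to the limit by continuity of $I$ and of the square root.
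\end{proof}

\subsection{Choice of the cut}
For $k\ge2$ put $R=R_k=2^{2^k}$ and $s=R^{1/4}$. Note that $R_{k+1}=R_k^2$. Hence it suffices to verify condition (b) of Lemma \ref{crit} with ranges $R_k^C$ and errors $O(R_k^{-\infty})$. For $z\in\bbZ^d$ and $0\le i\le k$ set
\begin{align*}
Y_z^i=B_{(3i+1)R}(Rz),\qquad E_z=Y_z^0,\qquad Y_z=Y_z^k.
\end{align*}
Let $V_k$ consist of the restrictions to $\bbZ^d$ of those continuous functions on $\bbR^d$ which are affine in each variable separately on every cube of the grid $R_k\bbZ^d$. This linear space contains $V_{k+1}$ and the affine functions, and it is closed under pointwise limits.

\begin{prop}\label{cut}
The following holds for all $k\ge C$. Let $\caF$ be a set of at most $R^{d+1}$ states, each obtained from a product state by a circuit of range at most $s/10$. Let $g_0:\bbZ^d\to\bbR$ be any function. Then there is $h\in V_k$, with values in $[0,R]\cap R^{-d}\bbZ$ and Lipschitz constant at most $R^{-1/4}$, such that
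\begin{align}\label{good}
\Delta_\varphi\bigl(E_z,Y_z;\{g+h\le0\}\bigr)\le R^{-k/8}
\end{align}
for all $z\in\bbZ^d$, all $\varphi\in\caF$ and all $2$-Lipschitz $g\in g_0+V_{k+1}$.
\end{prop}

\begin{proof}
Let $\chi(t)=\min(1,\max(0,t))$. For $0\le i<k$ set
\begin{align*}
b_{z,i}(x)=\prod_{j=1}^d\chi\bigl(3i+4-|x_j/R-z_j|\bigr).
\end{align*}
This function belongs to $V_k$, equals $1$ on $B_{(3i+3)R}(Rz)$, and vanishes outside $Y_z^{i+1}$. Take independent random variables $m_{z,i}$, uniform on $\{0,\dots,s-1\}$, and put
\begin{align*}
h=s\sum_{z,i}m_{z,i}b_{z,i}.
\end{align*}
At most $k(6k+4)^d$ terms are non-zero on a given grid cube. Each is bounded by $R^{1/2}$ and has Lipschitz constant at most $dR^{-1/2}$. So for large $k$ the function $h$ has the stated values and Lipschitz constant, even if some $m_{z,i}$ equals $s$.

Fix $z,\varphi,g$, and drop $z$ from the notation. Write $\Delta_i=\Delta_\varphi(Y^i,Y;\{g+h\le0\})$. We claim that
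\begin{align}\label{gain}
\mathbb E\,\Delta_i\le s^{-1}\,\mathbb E\,\Delta_{i+1},\qquad 0\le i<k.
\end{align}
Freeze all variables except $m_{z,i}$. For $m=0,\dots,s$, let $h^m$ be the function with $m_{z,i}=m$, and let $X_m=Y\cap\{g+h^m\le0\}$. These sets decrease with $m$ and agree outside $Y^{i+1}$. In particular $\Delta_{i+1}$ does not depend on $m$.

Let $r=\lfloor s/10\rfloor$ and $Z=B_{(3i+2)R}(Rz)$. Suppose that $y\in Z^{+r}$ is within $2r$ of some $x\in X_{m+1}$. Then $b_{z,i}(x)=1$. Since $g+h^m$ is $3$-Lipschitz,
\begin{align*}
(g+h^m)(y)\le(g+h^{m+1})(x)-s+6r\le0.
\end{align*}
So $y\in X_m$, and Lemma \ref{ext} gives $J_Y(X_{m+1}\cup Y^i)\le J_Y(X_m\setminus Y^i)$. The sum over $m$ therefore telescopes:
\begin{align*}
\sum_{m=0}^{s-1}\bigl(J_Y(X_m\cup Y^i)-J_Y(X_m\setminus Y^i)\bigr)
&\le J_Y(X_0\cup Y^i)-J_Y(X_s\cup Y^i)\\
&\le J_Y(X_0\cup Y^{i+1})-J_Y(X_0\setminus Y^{i+1})=\Delta_{i+1}.
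\end{align*}
This proves (\ref{gain}). As $\Delta_k=2S(Y)\le C|Y|$, we get $\mathbb E\,\Delta_0\le C|Y|R^{-k/4}$. By Markov's inequality, (\ref{good}) fails with probability at most $C|Y|R^{-k/8}$.

Next we let $\varphi$ and $g$ vary. The event (\ref{good}) depends on $g$ only through the inequalities $g(x)+v\le0$, with $x\in Y$ and $v\in[0,R]\cap R^{-d}\bbZ$. There are at most $R^C$ of them. The set $Y$ lies in a block of $2^d$ cubes of the grid $R_{k+1}\bbZ^d$, so $g|_Y$ ranges in an affine space of dimension at most $3^d$. Now $N$ affine inequalities in $l$ real variables have at most $(N+1)^l$ patterns of truth values. Hence only $R^C$ functions $g$ need be considered. The event $\mathcal E_z$, that (\ref{good}) fails at $z$ for some $\varphi$ and $g$, thus has probability at most $R^{C-k/8}$.

The event $\mathcal E_z$ depends only on the $m_{z',i}$ with $|z'-z|\le6k+2$. So it is independent of the family of all $\mathcal E_{z'}$ with $|z'-z|>12k+4$. The Lov\'asz local lemma \cite{AS} states that finitely many events of probability at most $p$, each independent of all but $l$ of the others, can be avoided simultaneously if $ep(l+1)\le1$. For large $k$ this applies to every finite set of the $\mathcal E_z$. By compactness, some choice of the $m_{z,i}$ avoids all of them.
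\end{proof}

We shall use the following bookkeeping twice. Colour $\bbZ^d$ by its $M=((6k+4)R)^d$ residue classes modulo $(6k+4)R$. For each site $y$ fix $z$ with $|y-Rz|\le R/2$, and write $E(y)=E_z$, $Y(y)=Y_z$. Then $B_{R/2}(y)\subset E(y)$, and distinct sites of the same colour have disjoint sets $Y(y)$.

A \emph{schedule} is a set of moves $\mu$, each with a site $y_\mu$ and one of at most $R^C$ times, such that simultaneous moves have distinct sites of the same colour. Let $\Past(x)$ be the smallest set of moves which contains every $\mu$ with $x\in Y(y_\mu)$, and which contains, together with $\mu$, every earlier $\mu'$ with $Y(y_{\mu'})\cap Y(y_\mu)\neq\emptyset$. Its sites lie within $R^C$ of $x$, so $|\Past(x)|\le R^C$. Even unitaries $w_\mu\in\hat\caA_{Y(y_\mu)}$, applied in order of time, form a circuit of range at most $R^C$. Only the gates in $\Past(x)$ affect the resulting state on $\hat\caA_x$.

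From now on $\omega$ is invariant and invertible, and $\tilde\omega=\omega\hot\omega'=\omega_0\circ\alpha$ is short-range entangled. If $\omega$ is itself short-range entangled we take $\tilde\omega=\omega$. By Lemma \ref{crit} there are circuits $\gamma_k$, with $2^d$ layers and range at most $s/10$, such that
\begin{align}\label{gk}
\sup_x\nn{\gamma_k(q_x)}_{\tilde\omega}=O(R^{-\infty}).
\end{align}

\subsection{Proof of Theorem \ref{conj}}
We erase the sites one at a time, in a carefully chosen order, and follow the canonical purification.

First, $\hat\omega_\Lambda\to\omega\hot\bar\omega$ on local observables as $\Lambda\uparrow\bbZ^d$. Indeed, let $a,b$ be supported in a finite set $X$, and let $P_X$ be the projection in (\ref{proj}) for $\gamma_k$. It commutes with $\bar b$, and $\tilde\omega(P_X)\to1$ as $k\to\infty$. In the purification of $\tilde\omega$ on a large $\Lambda$ we may therefore replace $a\bar b$ by $P_XaP_X\bar b$, with an error tending to $0$ with $k^{-1}$. By (\ref{proj}) and (\ref{close}) the expectation converges to $\tilde\omega(a)\overline{\tilde\omega(b)}$. Restricting to $\hat\caA$ gives the assertion.

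Fix a large $k$, and let $c(y)\in\{0,\dots,M-1\}$ be the colour of $y$. Apply Proposition \ref{cut} with $\caF=\{\omega_0\circ\gamma_k^{-1}\}$ and $g_0=c/(MR^d)$. Put $t=g_0+h$. This function takes at most $R^C$ values, and sites with the same value have the same colour. The functions $g_0-\lambda$, $\lambda\in\bbR$, are admissible in (\ref{good}). By (\ref{gk}), (\ref{close}) and the continuity, additivity and positivity of $\Delta$,
\begin{align*}
\Delta_\omega(E_z,Y_z;\{t\le\lambda\})\le\Delta_{\tilde\omega}(E_z,Y_z;\{t\le\lambda\})=O(R^{-\infty})
\end{align*}
uniformly in $z$ and $\lambda$.

For a site $y$ let $X_y=\{t\le t(y)\}$. The sets $X_y$ and $X_y\setminus\{y\}$ give the same value of $\Delta_\omega(E(y),Y(y);\cdot)$. Let $u,u'$ be the corresponding unitaries of Lemma \ref{markov} for $\omega$, and put $w_y=u'u^*$. This unitary is invariant. For the densities of $\omega$ it satisfies
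\begin{align}\label{erase}
\nn{w_y\rho_F^{1/2}-\rho_{F\setminus\{y\}}^{1/2}}_2=O(R^{-\infty})\qquad\text{whenever } F\cap Y(y)=X_y\cap Y(y).
\end{align}
The sites, in order of decreasing $t$, form a schedule. Let $\hat\gamma_k$ be the symmetric circuit with gates $w_y$.

Fix $x$, and a finite $\Lambda$ containing $Y(y)$ for all $y\in\Past(x)$. Start from $F=\Lambda$ and remove the sites of $\Past(x)$ in the order of the schedule. When the turn of $y$ comes, the sites already removed from $Y(y)$ are exactly those with $t>t(y)$. So (\ref{erase}) applies at every step. The gates in $\Past(x)$ thus carry $\rho_\Lambda^{1/2}$ to $\rho_{\Lambda\setminus\Past(x)}^{1/2}$, up to an error $O(R^{-\infty})$ independent of $\Lambda$. Since $x\in\Past(x)$, the last vector is fixed by $e_x$. Letting $\Lambda\uparrow\bbZ^d$, we obtain
\begin{align*}
\sup_x\nn{\hat\gamma_k(1-e_x)}_{\omega\hot\bar\omega}=O(R_k^{-\infty}).
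\end{align*}
The symmetric version of Lemma \ref{crit} completes the proof.\qed

\subsection{Proof of Theorem \ref{main} (i) and (ii)}
We now need a single cut which is good at all scales, and for all states met while $\tilde\omega$ is disentangled.

Choose a site $y_\mu$ in the support of each gate $v_\mu$ of $\gamma_k$. The gate is then supported in $E(y_\mu)$. Split each layer according to the colour of $y_\mu$. The gates now form a schedule with $N=2^dM$ times, and $\gamma_k=\gamma_k^1\cdots\gamma_k^N$. For $0\le j\le N$ set
\begin{align*}
\tilde\omega_{k,j}=\tilde\omega\circ\gamma_k^1\cdots\gamma_k^j,\qquad
\varphi_{k,j}=\omega_0\circ(\gamma_k^{j+1}\cdots\gamma_k^N)^{-1}.
\end{align*}
After merging the split layers again, $\gamma_k^{j+1}\cdots\gamma_k^N$ has range at most $s/10$. By (\ref{gk}) and (\ref{close}), the two states differ by $O(R^{-\infty})$ on each $\caA_{Y_z}$.

Take $k_0$ so large that Proposition \ref{cut} applies to $\caF=\{\varphi_{k,j}\}_j$ for all $k\ge k_0$, and that $\sum_{k\ge k_0}R_k^{-1/4}\le1/2$. Choose $h_{k_0},h_{k_0+1},\dots$ successively, taking $g_0=\sum_{k_0\le l<k}h_l$ at step $k$. Define
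\begin{align*}
h=\sum_{k\ge k_0}\bigl(h_k-h_k(0)\bigr),\qquad X=\{x\mid x_1+h(x)+\tfrac12\le0\}.
\end{align*}
The series converges pointwise and $h$ is $\frac12$-Lipschitz. Since each $h_k$ is bounded and the Lipschitz constants are summable, $h(x)=o(|x|)$.

For every $k$, the function $g=x_1+h+\frac12-h_k$ is $2$-Lipschitz and belongs to $g_0+V_{k+1}$. Thus the later choices do not spoil step $k$, and
\begin{align}\label{all}
\sup_{z,j}\Delta_{\tilde\omega_{k,j}}(E_z,Y_z;X)=O(R_k^{-\infty}).
\end{align}
The function $x_1+h(x)$ increases by at least $\frac12$ from $(x_1,y)$ to $(x_1+1,y')$ when $|y-y'|\le1$. Hence $X=\{x_1<n(y)\}$ for a $1$-Lipschitz integer function $n$, with $n(0)=0$ and $n(y)=o(|y|)$. We have $\caS_n(X)=H_L$.

Choose $\Lambda\uparrow\bbZ^d$ along which $\hat\omega_{\Lambda\cap X}$ and $\hat\omega'_{\Lambda\cap X}$ converge, and call the limits $\Psi$ and $\Psi'$. For $x\in X$, place $\caA_x$ at $\caS_nx$ and $\bar\caA_x$ at $\caR\caS_nx$, and do the same for the system of $\omega'$. Then $\Psi$ is a state on the mirror double which extends $(\caS_n)_*\omega|_{H_L}$. Property (i) follows from (\ref{pur}).

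For (ii) we show that $\Psi\hot\Psi'$, the limit of the purifications of $\tilde\omega$ on $\Lambda\cap X$, is short-range entangled. Fix $k$. For a gate $v_\mu$ at time $j$, define an even unitary $w_\mu$ in the doubled algebra of $X\cap Y(y_\mu)$ as follows.
\begin{enumerate}
\item If the support of $v_\mu$ lies in $X$, let $w_\mu=v_\mu\bar v_\mu$.
\item If it lies in $X^c$, let $w_\mu=1$.
\item Otherwise let $w_\mu=u'u^*$. Here $u,u'$ are given by Lemma \ref{markov} and (\ref{all}) for $\tilde\omega_{k,j-1}$ and $\tilde\omega_{k,j}$ respectively, with the sets $E(y_\mu),Y(y_\mu),X$.
\end{enumerate}
On the mirror double, a unitary of the first kind is a pair of gates of diameter at most $2R$. In the third case $\caS_nY(y_\mu)$ meets both $H_L$ and its complement, so the whole support of $w_\mu$ has diameter at most $CkR$. Therefore the $w_\mu$ form a circuit $\hat\gamma_k$ of range at most $R^C$ on the mirror double.

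Fix $x\in X$ and a large $\Lambda$. Apply to $\tilde\omega$ only the gates $v_\mu$ in $\Past(x)$, in order of time. Let $\xi_\mu^-$ and $\xi_\mu^+$ be the square roots of the densities on $\Lambda\cap X$ just before and just after the gate $v_\mu$. We claim that
\begin{align*}
\nn{w_\mu\xi_\mu^--\xi_\mu^+}_2=O(R^{-\infty}),
\end{align*}
independently of $\Lambda$. In the first case $\xi^+_\mu=v_\mu\xi_\mu^-v_\mu^*$, and in the second $\xi_\mu^+=\xi_\mu^-$, so there is no error. In the third case, by the definition of $\Past(x)$, the two states coincide on $Y(y_\mu)$ with $\tilde\omega_{k,j-1}$ and $\tilde\omega_{k,j}$. They coincide with each other outside $E(y_\mu)$. So the claim follows from Lemma \ref{markov}.

The last of these vectors gives the expectation $\tilde\omega\gamma_k(q_x)$ to both $q_x$ and $\bar q_x$. Add the errors, use (\ref{gk}), and let $\Lambda\uparrow\bbZ^d$. This gives
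\begin{align*}
\sup_{x\in X}\Bigl(\nn{\hat\gamma_k(q_x)}_{\Psi\hot\Psi'}+\nn{\hat\gamma_k(\bar q_x)}_{\Psi\hot\Psi'}\Bigr)=O(R_k^{-\infty}).
\end{align*}
By Lemma \ref{crit}, $\Psi\hot\Psi'$ is short-range entangled. This proves (ii).\qed

\subsection{Comparison of phases}
It remains to show that $\Psi$ is in the phase of $\omega$.

\begin{prop}\label{cone}
Let $\omega_1,\omega_2$ be invariant invertible states on $\bbZ^d$. Suppose that their systems, and the states themselves, coincide on one of the cones $\{\pm x_1\ge3(1+|y|)\}$. Then $\omega_1\approx\omega_2$.
\end{prop}

\begin{proof}
By symmetry we may take the cone $\caC$ with the sign $+$. Let $Q_0$ be its complement. By Theorem \ref{conj}, $(\omega_2\hot\bar\omega_2)\circ\alpha=\hat\tau$ for a symmetric LGA $\alpha$, with generator $H_x(t)$. The terms $\Pi_\caC H_x(t)$, $x\in\caC$, generate a symmetric LGA $\alpha'$ supported in $\caC$. It acts also on the system $\caB$ of $\omega_1\hot\bar\omega_2$. Put $\psi=(\omega_1\hot\bar\omega_2)\circ\alpha'$.

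Let $\psi_0$ be the invariant product state of $\caB$ which equals $\hat\tau$ on $\caC$, and on $Q_0$ is given by one fixed state for each isomorphism class of sites. Let $q_x$ refer to $\psi_0$. By Duhamel's formula and (\ref{lr}), $\nn{\alpha(e_x)-\alpha'(e_x)}=O(\ell^{-\infty})$ for $x\notin Q_0^{+\ell}$. Since the two states coincide on $\caC$,
\begin{align}\label{far}
\sup_{x\notin Q_0^{+\ell}}\psi(q_x)=O(\ell^{-\infty}).
\end{align}

At each site of $W_4$ with $j\ge1$, put one copy of each of the finitely many kinds of sites, with their states, which occur in $(\caB,\psi_0)$ and in $(\hat\caB,\hat\tau)$. This defines an invariant product state $p$. We show that a symmetric LGA carries $\psi\hot p$ to $\psi_0\hot p$.

Fix $\ell$, and put $Q=Q_0^{+\ell}$ and $Q'=Q_0^{+4\ell}$. For $j\ge1$ and $(x_1,y)\in Q'$, the point $((x_1-j-16\ell,y),j)$ belongs to $W_4$. Using these points, we find in each layer $j\ge1$ a copy of $(\hat\caB_{Q'},\hat\tau)$ and a separate copy of $(\caB_Q,\psi_0)$. Denote by $\mathcal U_j$ the factor $\caB_Q$ of the former, and by $\mathcal V_j$ the latter. Let $\mathcal U_0$ be the factor $\caB_Q$ of the original system.

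The state $\psi$ is invariant and invertible. By Theorem \ref{conj}, Lemma \ref{crit} and (\ref{close}), there is a symmetric circuit $\gamma$ of range at most $\ell$ such that $\hat\tau\circ\gamma^{-1}$ and $\psi\hot\bar\psi$ differ by $O(\ell^{-\infty})$ on balls of radius $\ell$. Keep only the gates supported in $Q'$, and call the result $\gamma'$. This does not change the prepared state on those balls of radius $\ell$ which meet $Q$. Apply the following three operations to $\psi\hot p$.
\begin{enumerate}
\item Apply $(\gamma')^{-1}$ in every layer $j\ge1$.
\item Swap $\mathcal U_j$ with $\mathcal V_{j+1}$ for all $j\ge0$, site by site. Then swap $\mathcal V_j$ with $\mathcal U_j$ for all $j\ge1$.
\item Apply $\gamma'$ in every layer $j\ge1$.
\end{enumerate}
Each site has an invariant even pure state, so $G$ acts on it by even unitaries. The graded swaps are therefore even and invariant, and the three operations form a symmetric circuit of range at most $C\ell$.

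The second operation moves the content of $\mathcal U_j$ to $\mathcal U_{j+1}$. It leaves $\mathcal U_0$ and all $\mathcal V_j$ in the state $\psi_0$. The sites of layer $0$ outside $Q$ are controlled by (\ref{far}).

Now consider the copy of $\hat\caB_{Q'}$ in a layer $j\ge1$, and a ball $B$ of radius $\ell$. If $B$ does not meet $Q$, the second operation does not affect it. If $B$ meets $Q$, then up to $O(\ell^{-\infty})$ the state on $B$ changes from $\psi|_B\hot\bar\psi|_B$ to $\psi|_{B\cap Q}\hot\psi|_{B\setminus Q}\hot\bar\psi|_B$. These two states differ by $O(\ell^{-\infty})$, because $\psi|_{B\setminus Q}$ is that close to a pure state, by (\ref{far}). The expectation of $\gamma'(1-e_x)$ is zero before the second operation, so it is $O(\ell^{-\infty})$ after it. This is the final expectation of $1-e_x$.

Condition (b) of Lemma \ref{crit} thus holds on $W_4$, with symmetric circuits. So symmetric LGAs connect
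\begin{align*}
\omega_1\hot\hat\tau\hot p,\qquad \omega_1\hot\bar\omega_2\hot\omega_2\hot p,\qquad \psi_0\hot\omega_2\hot p,
\end{align*}
where the first step is Theorem \ref{conj} for $\omega_2$. Hence $\omega_1\approx\omega_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (iii)]
Put $l(x_1)=\max(0,\lfloor-x_1/2\rfloor)$. Let $m(x)$ be the point of $[-l(x_1),l(x_1)]$ nearest to $n(y)$, and define $f(x_1,y)=(x_1-m(x),y)$. This map is Lipschitz and its fibres have at most three points. So $f_*\omega$ is invariant and invertible.

The map $f$ sends $H_L$ into itself and is the identity on $\{x_1\ge0\}$. By Proposition \ref{cone}, $\omega\approx f_*\omega$.

We have $|m(x)|\le|n(y)|\le|y|$. If $f(x)$ or $\caS_n(x)$ lies in the cone $\{-x_1\ge3(1+|y|)\}$, then $l(x_1)\ge|y|$, and so $f(x)=\caS_n(x)$. Hence $f_*\omega$, $(\caS_n)_*\omega$ and $\Psi$ coincide on this cone. By Proposition \ref{cone} again, $f_*\omega\approx\Psi$.
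\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
Conjugation and $\caR_*$ preserve $\approx$. CRT-invariance means that $\caR_*\bar\Psi=\Psi$. So $\caR_*\bar\omega\approx\Psi\approx\omega$, and hence $\caR_*\omega\approx\bar\omega$. By Theorem \ref{conj} this is the inverse phase. An on-site anti-linear symmetry of $\omega$ identifies $\bar\omega$ with $\omega$ site by site, so the last assertion also follows from Theorem \ref{conj}.
\end{proof}

\end{document}
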